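\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Saito}{Saito's Criterion}
\newtheorem*{Irred}{Irreducibility of Standard Modules}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Osc}{\operatorname{Osc}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\wV}{\widehat{V}}
\newcommand{\wxi}{\widehat{\xi}}
\newcommand{\wom}{\widehat{\omega}}
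\newcommand{\wal}{\widehat{\alpha}}

\begin{document}

\title[Linear syzygies of all special linear series]{Linear Syzygies of All Special Linear Series on a General Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every line bundle $L$ on a general curve satisfies $K_{p,1}(L) = 0$ for $p \geq r/(s+1)$, where $r = h^0(L) - 1$ and $s = h^1(L)$. The case of the canonical bundle is Voisin's theorem on Green's conjecture, and the case $p = 1$ is Teixidor's theorem on the injectivity of the multiplication map. As a function of $r$ and $s$, the bound is optimal up to an error of one. We also show that the image of the curve lies on at most $\binom{r-s}{2}$ independent quadrics. The proof lifts syzygies from a cuspidal curve to an osculating variety, where they are controlled by Dunkl operators.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective complex curve of genus $g \geq 2$, and let $L$ be a line bundle of degree $d$ on $X$. We write
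\[
r = h^0(L) - 1, \qquad s = h^1(L) = g-d+r, \qquad \rho = g - (r+1)s,
\]
and assume that $r \geq 1$. For $p \geq 1$, the Koszul cohomology groups $K_{p,1}(X,L)$ form the linear strand of the minimal free resolution of the image of $X$ in $\PP^r$. Thus $K_{1,1}(X,L)$ is the kernel of
\[
\mu_2 : \Sym^2 H^0(L) \rightarrow H^0(L^2),
\]
the group $K_{2,1}(X,L)$ consists of the linear relations among these quadrics, and so on. We write $b_{p,1}$ for the dimension of $K_{p,1}$.

When both $X$ and $L \in W^r_d(X)$ are general, the number $b_{1,1}$ is given by the maximal rank conjecture for quadrics, for which Jensen and Payne gave a tropical proof \cite{JP16}. Larson has since proved the maximal rank conjecture in all degrees \cite{Lar17}. One would like to go further in two directions. The first is to pass from equations to higher syzygies, as in the minimal syzygy conjecture of Aprodu and Farkas \cite[Conjecture~5.8]{AF11}. The second is to pass from a general linear series to \emph{all} linear series on a general curve, as in the Gieseker--Petri theorem and the strong maximal rank conjecture \cite{AF11}. Farkas and Ortega proposed a conjecture that combines the two, predicting that $K_{p,1}(X,L)$ vanishes for all $L \in W^r_d(X)$ in a certain numerical range \cite[Conjecture~5.4]{FO11}.

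Our main result is a vanishing theorem of this combined type. It places no restriction on the genus, the rank, or the Brill--Noether number.

\begin{theorem} \label{thm:main}
Let $X$ be a general curve of genus $g$. Then, for every line bundle $L$ on $X$,
\[
K_{p,1}(X,L) = 0 \quad \mbox{ for all } \quad p \geq \frac{r}{s+1}.
\]
\end{theorem}

\noindent For $L = K_X$, this says that $K_{p,1}(X,K_X) = 0$ for $p \geq \lfloor g/2 \rfloor$, which is Green's conjecture for the general curve, proved by Voisin \cite{Voi02, Voi05}. For $p = 1$, it says that $\mu_2$ is injective for every line bundle of degree at most $g+1$, which is a theorem of Teixidor i Bigas \cite{Tei03}. Neither result is used in the proof.

When the linear syzygies do not vanish, we can still bound their number. Let $R_N \subset \PP^N$ be the rational normal curve, and let $\Osc^s R_N$ be the union of its osculating $s$-planes.

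\begin{theorem} \label{thm:betti}
Let $X$ be a general curve of genus $g$. Then every line bundle $L$ on $X$ has the following properties.
\begin{enumerate}
\item If $r \geq s$, then the kernel of $\mu_2$ has dimension at most $\binom{r-s}{2}$.
\item If $\rho \leq r+s+1$, then $b_{p,1}(X,L) \leq b_{p,1}(\Osc^s R_{r+s})$ for all $p \geq 1$.
\end{enumerate}
\end{theorem}

\noindent The first statement is Castelnuovo's bound when $s = 0$ and Max Noether's theorem for the general curve when $L = K_X$. The hypothesis of the second holds throughout the range $\rho < r-2$ of the strong maximal rank conjecture.

A dimension count shows that Theorem~\ref{thm:main} is close to optimal. Let $\ell(L)$ be the length of the linear strand, that is, the largest $p$ such that $K_{p,1}(X,L) \neq 0$, or zero if there is no such $p$.

\begin{corollary} \label{cor:length}
Every special line bundle $L$ on a general curve satisfies
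\[
\left\lfloor \frac{r(r+1)}{d} \right\rfloor - 1 \ \leq \ \ell(L) \ \leq \ \left\lfloor \frac{r-1}{s+1} \right\rfloor .
\]
\end{corollary}

\noindent Since $d = r(s+1) + \rho$, the two bounds differ by at most one when $\rho = 0$, and by at most two when $\rho \leq (s+1)^2$. They coincide when $s+1$ divides $r$ and $\rho \leq s+1$. For instance, a general curve of genus $43$ has a four-dimensional family of linear series of rank $12$ and degree $52$, and every one of them has $K_{2,1} \neq 0$ and $K_{3,1} = 0$.

\begin{remark}
Earlier work on higher syzygies of general curves is mostly concerned with the canonical bundle and with nonspecial line bundles; for the latter, see \cite{FK16, LLP26}. For $s \geq 2$ and $\rho = 0$, Farkas computed the virtual classes of the loci in $\overline{\cM}_g$ where extra syzygies appear. He showed that these loci are divisors in the case of quadrics, and two cases involving higher syzygies were checked by computer \cite{Far09}. Results that hold for all linear series include, besides Teixidor's theorem, the cases of the strong maximal rank conjecture in \cite{FO11, FJP20, LOTZ18}, two of which are used in \cite{FJP20} to show that $\overline{\cM}_{22}$ and $\overline{\cM}_{23}$ are of general type. See \cite{Rob26} for further cases and a survey.
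\end{remark}

\begin{remark}
We do not prove the minimal syzygy conjecture or the conjecture of Farkas and Ortega in full. When $\rho = 0$, the dimension count predicts that $K_{p,1}$ vanishes for $p \geq \frac{r+2}{s+1} - 1$. Theorem~\ref{thm:main} gives exactly this range if $r$ is congruent to $0$ or $-1$ modulo $s+1$, and misses one value of $p$ otherwise. The theorem does not improve as $\rho$ grows, and for nonspecial line bundles it reduces to a classical bound.
\end{remark}

The proof has two steps. We first specialize $X$ to a rational curve with $g$ cusps, following Eisenbud and Harris \cite{EH83}. Every section of the dualizing sheaf of this curve is exact. By integrating products of sections of $L$ and of its Serre dual, we construct a rational curve in $\PP^{r+s}$, and we show that every linear syzygy of $L$ lifts to the $s$th osculating variety of this curve. In the second step, we interpret the linear syzygies of an osculating variety as vector-valued quasi-invariants of the symmetric group, in the sense of Berest and Chalykh \cite{BC11}, and use Dunkl operators to show that there are none of small degree.

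\begin{remark}
For the canonical bundle, the first step is the familiar fact that a cuspidal canonical curve is a hyperplane section of the tangent developable of $R_g$. That approach to Green's conjecture was proposed by O'Grady and by Buchweitz and Schreyer \cite{Eis92}, and was completed by Aprodu, Farkas, Papadima, Raicu, and Weyman using Koszul modules \cite{AFPRW19}. For other line bundles, our osculating variety is an analogue of the projectivization of the vector bundle on a $K3$ surface that Lazarsfeld attaches to a linear series \cite{Laz86}. Curves on $K3$ surfaces can fail the maximal rank condition for quadrics when $s \geq 2$ \cite{Voi92}, so one should not expect this degeneration to reach the missing value of $p$.
\end{remark}

\section{Preliminaries} \label{sec:prelim}

Throughout, $p$ is a positive integer and $k = p+1$. Let $V$ be a finite dimensional vector space, and write $\iota_u$ for contraction with $u \in V^*$ on the exterior algebra of $V$. We view an element $\omega \in V \otimes \bigwedge^p V$ as a linear map $u \mapsto \omega(u)$ from $V^*$ to $\bigwedge^p V$. The space $\bigwedge^k V$ is embedded in $V \otimes \bigwedge^p V$ by sending $\xi$ to the map $u \mapsto \iota_u \xi$.

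\begin{definition}
Let $Y$ be a nondegenerate irreducible subvariety of the projective space of lines in $V^*$. A \emph{cycle} on $Y$ is an element $\omega \in V \otimes \bigwedge^p V$ such that
\[
\iota_u \, \omega(u) = 0
\]
for all $u$ in the affine cone over $Y$. We write $K_{p,1}(Y)$ for the space of cycles modulo $\bigwedge^k V$.
\end{definition}

\noindent The map $\omega \mapsto \iota_u \omega(u)$ is the Koszul differential, so this is the usual Koszul cohomology group $\Tor_p^{\Sym V}(\Sym V / I_Y, \CC)_{p+1}$ of \cite{Gre84}.

Suppose $V$ is a space of sections of a torsion free sheaf of rank one on an integral curve. We write $K_{p,1}(V)$ for the group attached to the closure of the image of the corresponding rational map. If $V = H^0(X,L)$, this is $K_{p,1}(X,L)$, because a section of $L^2$ that vanishes at a general point is zero. If $V' \subset V$, then $V' \otimes \bigwedge^p V'$ meets $\bigwedge^k V$ in $\bigwedge^k V'$, and therefore
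\begin{equation} \label{eq:sub}
b_{p,1}(V') \leq b_{p,1}(V).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:length}]
The upper bound is Theorem~\ref{thm:main}. For the lower bound, suppose that $p \geq 1$ and $(p+1)d \leq r(r+1)$. We must show that $K_{p,1}(X,L) \neq 0$. Since $d \geq r(s+1)$, we have $(p+1)(s+1) \leq r+1$, so $r \geq 3$ and $r - p \geq s$. The function $b_{p,1}$ is upper semicontinuous on $W^r_d(X) \smallsetminus W^{r+1}_d(X)$, so we may assume that $L$ is very ample \cite{EH83}. The Gieseker--Petri theorem and the basepoint free pencil trick then show that $L^2$ is nonspecial.

Let $M$ be the kernel of $H^0(L) \otimes \cO_X \rightarrow L$. For general points $z_1, \ldots, z_{r-1}$, there is an exact sequence \cite[\S1.4]{Laz89}
\[
0 \rightarrow L^{-1}(z_1 + \cdots + z_{r-1}) \rightarrow M \rightarrow \bigoplus_i \cO_X(-z_i) \rightarrow 0 .
\]
Hence $\bigwedge^{p-1} M \otimes L^2$ is filtered by line bundles of the form $L(D)$ and $L^2(-D')$, where $D$ and $D'$ are general effective divisors of degrees $r-p+1$ and $p-1$. All of these are nonspecial, so
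\[
h^0 \Big( \bigwedge\nolimits^{p-1} M \otimes L^2 \Big) = \binom{r}{p-1} \Big( \frac{d}{r}(r+1-p) + r+1-s \Big).
\]
The group $K_{p,1}(X,L)$ is the kernel of the Koszul map to this space from the quotient of $H^0(L) \otimes \bigwedge^p H^0(L)$ by $\bigwedge^k H^0(L)$, which has dimension
\[
\binom{r}{p-1} \frac{(r+1)(r+2)}{p+1} .
\]
Since $d/r \leq (r+1)/(p+1)$, the second dimension exceeds the first by at least $s\binom{r}{p-1}$, which is positive.
\end{proof}

We will use two results about the symmetric group $S_k$. Fix a positive integer $c$, and let $\CC[x] = \CC[x_1, \ldots, x_k]$. Consider the graded module
\[
Q_c = \{ (f_1, \ldots, f_k) \in \CC[x]^k \ | \ (x_i - x_j)^{2c} \mbox{ divides } f_i - f_j \mbox{ for all } i \neq j \} .
\]
It is both a module of vector-valued quasi-invariants \cite{BC11} and the module of logarithmic vector fields of the braid arrangement with multiplicity $2c$; see \cite{AEFY21} for the relation between these two theories. The first result is a special case of the freeness criterion for multiarrangements \cite{Zie89}.

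\begin{Saito}
If $k$ homogeneous elements of $Q_c$ are linearly independent over $\CC[x]$, and the sum of their degrees is $2c\binom{k}{2}$, then they form a basis for $Q_c$.
\end{Saito}

Let $s_{ij}$ denote the transposition of $i$ and $j$. The \emph{rational Cherednik algebra} $H_c$ is generated by $\CC[x]$, the group $S_k$, and the commuting \emph{Dunkl operators}
\begin{equation} \label{eq:dunkl}
T_i = \frac{\partial}{\partial x_i} - c \sum_{j \neq i} \frac{1}{x_i - x_j}(1 - s_{ij}) .
\end{equation}
It is spanned by the products $a(x) \, w \, b(T)$, where $a$ and $b$ are polynomials and $w \in S_k$. A \emph{standard module} is an $H_c$-module of the form $\CC[x] \otimes \tau$, where $\tau$ is an irreducible representation of $S_k$ that is killed by all of the $T_i$. For the second result, see \cite{BEG03} or \cite{GGOR03}.

\begin{Irred}
If $c$ is an integer, then every standard module over $H_c$ is irreducible.
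\end{Irred}

\section{Syzygies of osculating varieties} \label{sec:osc}

For a nondegenerate irreducible curve $\Gamma \subset \PP^N$ and $0 \leq s \leq N$, let $\Osc^s \Gamma$ be the closure of the union of the osculating $s$-planes at general points of $\Gamma$. In this section we prove the following.

\begin{proposition} \label{prop:osc}
Let $\Gamma \subset \PP^N$ be a nondegenerate irreducible curve.
\begin{enumerate}
\item For all $p$, we have $b_{p,1}(\Osc^s \Gamma) \leq b_{p,1}(\Osc^s R_N)$.
\item If $N \geq 2s$, then $b_{1,1}(\Osc^s R_N) = \binom{N-2s}{2}$.
\item If $N < (s+1)(p+1)$, then $b_{p,1}(\Osc^s R_N) = 0$.
\end{enumerate}
\end{proposition}

We begin with two lemmas on the module $Q_c$. They are known \cite{Ter02, BC11}, as are integral formulas of the kind we use \cite{FWY23}, but the proofs are short and we need the explicit form of the generators. Let $S_k$ act on $\CC[x]^k$ by permuting both the variables and the components. This action preserves $Q_c$. Let $Q_c^0 \subset Q_c$ be the submodule where $f_1 + \cdots + f_k = 0$, so that
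\[
Q_c = Q_c^0 \oplus \CC[x] \cdot (1, \ldots, 1).
\]

\begin{lemma} \label{lem:dunkl}
The operators \eqref{eq:dunkl} preserve $Q_c$ and $Q_c^0$. If $f \in Q_c$ has degree at most $N$ in each variable, then so does $T_i f$.
\end{lemma}

\begin{proof}
Let $f \in Q_c$. Every component of $(1-s_{ij})f$ vanishes where $x_i = x_j$, so $T_i f$ is a vector of polynomials. The statement about degrees is clear, and so is the fact that $T_i$ preserves the condition $f_1 + \cdots + f_k = 0$.

Fix $a \neq b$. We must show that $(x_a - x_b)^{2c}$ divides $(T_if)_a - (T_if)_b$. The terms of \eqref{eq:dunkl} with $\{i,j\} \neq \{a,b\}$ have this property individually, because $(1-s_{ij})f$ is in $Q_c$ and $x_i - x_j$ is prime to $x_a - x_b$. So does the term $\partial f/\partial x_i$, if $i \notin \{a,b\}$. By symmetry, it remains to consider $i = a$. Write $f_a - f_b = (x_a - x_b)^{2c} h$, and let $\bar h$ be obtained from $h$ by exchanging $x_a$ and $x_b$. The two remaining terms contribute
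\[
(x_a - x_b)^{2c} \frac{\partial h}{\partial x_a} + c\,(x_a - x_b)^{2c-1}(h - \bar h),
\]
which is divisible by $(x_a - x_b)^{2c}$.
\end{proof}

Let $P(t) = (t-x_1) \cdots (t-x_k)$. For $\lambda \in \CC^k$ with $\lambda_1 + \cdots + \lambda_k = 0$, let $\varphi^\lambda$ be the vector whose components have sum zero and satisfy
\[
\varphi^\lambda_a - \varphi^\lambda_b = \int_{x_b}^{x_a} P(t)^c \sum_{j} \frac{\lambda_j}{t - x_j} \, dt .
\]
It is homogeneous of degree $ck$. Each term of the integrand has at least $2c-1$ factors of the form $t - x_a$ or $t - x_b$, so $\varphi^\lambda$ is in $Q_c^0$.

\begin{lemma} \label{lem:singular}
The module $Q_c^0$ is a standard module over $H_c$, generated by the vectors $\varphi^\lambda$. These are the only homogeneous elements of $Q_c^0$ that are killed by all of the $T_i$.
\end{lemma}

\begin{proof}
Give the variables distinct real values, and suppose that $\varphi^\lambda$ vanishes at this point for some real $\lambda$. The polynomial $h(t) = \sum_j \lambda_j P(t)/(t-x_j)$ has degree at most $k-2$. The integral of $P^{c-1}h$ over each of the $k-1$ intervals between consecutive roots of $P$ is zero, so $h$ has a root in the interior of each of them. Hence $h = 0$ and $\lambda = 0$.

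It follows that, as $\lambda$ runs through a real basis of the sum zero vectors, the $\varphi^\lambda$ and $(1, \ldots, 1)$ are linearly independent over $\CC[x]$. The sum of their degrees is $ck(k-1)$, so they form a basis for $Q_c$, by Saito's criterion. Thus $Q_c^0 = \CC[x] \otimes \tau$, where $\tau = \{\varphi^\lambda\}$ is the irreducible reflection representation of $S_k$. The $T_i$ lower degrees, so they kill $\tau$, and $Q_c^0$ is a standard module.

Now let $f \in Q_c^0$ be nonzero, homogeneous, and killed by all of the $T_i$. The submodule $H_c f$ has no nonzero elements of degree less than $\deg f$. Since $Q_c^0$ is irreducible, this submodule contains $\tau$. Hence $\deg f = ck$ and $f \in \tau$.
\end{proof}

The key point is the following lower bound on the degree in a \emph{single} variable.

\begin{lemma} \label{lem:degree}
If $f \in Q_c$ has degree less than $ck$ in each variable, then $f_1 = \cdots = f_k$.
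\end{lemma}

\begin{proof}
Let $B$ be the space of elements of $Q_c^0$ that have degree less than $ck$ in each variable. After subtracting from each component of $f$ the average of the components, it suffices to show that $B = 0$. The space $B$ is graded, and it is preserved by the Dunkl operators, by Lemma~\ref{lem:dunkl}. If $B \neq 0$, then a nonzero homogeneous element of minimal degree is killed by all of the $T_i$. By Lemma~\ref{lem:singular}, it is equal to $\varphi^\lambda$ for some $\lambda \neq 0$.

Choose $a$ such that $\lambda_a \neq 0$, and let $b \neq a$. The coefficient of $x_a^{ck}$ in $\varphi^\lambda_a - \varphi^\lambda_b$ is found by setting $x_a = 1$ and the other variables equal to zero. It is
\[
\int_0^1 t^{c(k-1)}(t-1)^c \Big( \frac{\lambda_a}{t-1} - \frac{\lambda_a}{t} \Big) dt = \lambda_a \int_0^1 t^{c(k-1)-1}(t-1)^{c-1} \, dt \neq 0 .
\]
This contradicts the fact that $\varphi^\lambda$ is in $B$.
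\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:osc}]
Let $U$ be the space of linear forms on $\PP^N$, and let $\gamma(x) \in U^*$ be a local analytic parametrization of $\Gamma$ at a general point. Evaluation on $\gamma$ identifies $U$ with a space of power series in $x$. Since the point is general, the orders of vanishing of these power series are $0, 1, \ldots, N$. An element of $U \otimes \bigwedge^p U$ is then a power series $\omega(x; y_1, \ldots, y_p)$ that is alternating in the last $p$ variables. Writing $z$ for a list of $p-1$ variables, put
\[
q(x,y;z) = \omega(x;y,z) + \omega(y;x,z) .
\]
Note that $\omega$ is in $\bigwedge^k U$ if and only if $q = 0$.

We claim that $\omega$ is a cycle on $\Osc^s \Gamma$ if and only if
\begin{equation} \label{eq:div}
(x-y)^{2s+2} \mbox{ divides } q(x,y;z).
\end{equation}
Let $q_{ij}$ be the restriction of $\partial_x^i \partial_y^j q$ to $y = x$. The osculating $s$-plane is spanned by $\gamma, \gamma', \ldots, \gamma^{(s)}$. So, by polarization, $\omega$ is a cycle if and only if $q_{ij} = 0$ for all $i,j \leq s$. This clearly follows from \eqref{eq:div}. For the converse, we show by induction on $n \leq 2s+1$ that $q_{ij} = 0$ whenever $i + j = n$. The identity $\partial_x q_{ij} = q_{i+1,j} + q_{i,j+1}$ and the inductive hypothesis show that $(-1)^i q_{i,n-i}$ is independent of $i$. If $n \leq 2s$, then one of these functions vanishes by assumption. If $n = 2s+1$, then they vanish because $q_{s,s+1} = q_{s+1,s}$. This proves the claim.

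The homogeneous part of lowest degree of an element of $U \otimes \bigwedge^p U$ is a polynomial of degree at most $N$ in each variable, alternating in the last $p$ variables. If $\omega$ satisfies \eqref{eq:div}, then so does this polynomial, which is therefore a cycle on $\Osc^s R_N$. A finite dimensional space of power series has the same dimension as the span of its lowest degree parts, and (1) follows.

By the claim, $K_{1,1}(\Osc^s R_N)$ is the space of polynomials $(x-y)^{2s+2}h(x,y)$, where $h$ is symmetric and has degree at most $N - 2s - 2$ in each variable. This proves (2).

For (3), let $\omega$ be a cycle on $\Osc^s R_N$, and define
\[
f_i = (-1)^{i-1} \omega(x_i; x_1, \ldots, x_{i-1}, x_{i+1}, \ldots, x_k) .
\]
Then $f_i - f_j = \pm q(x_i,x_j;z)$, where $z$ lists the remaining variables. Hence $f$ is in $Q_{s+1}$, and it has degree at most $N < (s+1)k$ in each variable. By Lemma~\ref{lem:degree}, we have $q = 0$, so $\omega$ is in $\bigwedge^k U$.
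\end{proof}

\section{Linear series on a cuspidal curve} \label{sec:cusp}

By a \emph{cuspidal curve} we mean an integral projective curve $X_0$, with normalization $\PP^1$, whose only singularities are ordinary cusps. If $t$ is a local coordinate on $\PP^1$ centered at a cusp, then a rational function lies in the local ring of $X_0$ if and only if it is regular at $t = 0$ and its derivative vanishes there. A section of the dualizing sheaf $K_{X_0}$ is a rational differential with poles of order at most two at the cusps, no other poles, and no residues. In particular, it is the differential of a rational function.

\begin{notation} \label{not:cusp}
Let $L$ be a globally generated line bundle on $X_0$, and let $V = H^0(X_0,L)$, of dimension $r+1$. Let $e$ be the evaluation map, viewed as a section of $V^* \otimes L$. Fix linearly independent sections $\sigma_1, \ldots, \sigma_s$ of $K_{X_0} \otimes L^{-1}$. Each $\sigma_i e$ is a section of $V^* \otimes K_{X_0}$, so we may choose $V^*$-valued rational functions $\alpha_i$ such that
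\[
d\alpha_i = \sigma_i e .
\]
Let $A$ be a vector space with basis $a_1, \ldots, a_s$, and put
\[
\wV = V \oplus A, \qquad \wal_i = \alpha_i + a_i^* .
\]
Thus $\wal_i$ is a rational function with values in $\wV^* = V^* \oplus A^*$. For general $x \in \PP^1$, let $E_x \subset \wV^*$ be the span of $e(x), \wal_1(x), \ldots, \wal_s(x)$.
\end{notation}

\begin{lemma} \label{lem:curve}
There is a nondegenerate rational curve $\Gamma$, in the projective space $\PP^{r+s}$ of lines in $\wV^*$, whose osculating $s$-plane at a general point $x$ is given by $E_x$.
\end{lemma}

\begin{proof}
If $s = 0$, take the image of $X_0$. Otherwise, choose a coordinate $x$ and a rational trivialization of $L$, so that $\wal_i' = h_i e$ for rational functions $h_1, \ldots, h_s$. These are linearly independent over $\CC$, so their Wronskian is nonzero, and there are rational functions $m_1, \ldots, m_s$ such that $\sum_i m_i h_i^{(l)}$ is zero for $l < s-1$ and one for $l = s-1$. Differentiating, we find that
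\begin{equation} \label{eq:adjoint}
\sum_i m_i^{(j)} h_i^{(l)} = \left\{ \begin{array}{ll} 0 & \mbox{ if } j + l < s-1, \\ (-1)^j & \mbox{ if } j + l = s-1. \end{array} \right.
\end{equation}
In particular, the matrix $(m_i^{(j)})_{0 \leq j < s}$ is invertible.

Let $\gamma = \sum_i m_i \wal_i$. By \eqref{eq:adjoint} with $l = 0$, we have $\gamma^{(j)} = \sum_i m_i^{(j)} \wal_i$ for $j < s$, and
\[
\gamma^{(s)} = \sum_i m_i^{(s)} \wal_i + (-1)^{s-1} e .
\]
Therefore $\gamma, \ldots, \gamma^{(s)}$ span $E_x$. If an element of $\wV$ vanishes identically on $\gamma$, then it vanishes on $e$, so it lies in $A$, and it vanishes on each $\wal_i$, so it is zero. Hence $\gamma$ parametrizes a nondegenerate curve.
\end{proof}

\begin{example}
Suppose $X_0$ has $g$ cusps, at the roots of a polynomial $F$ of degree $g$, and let $L = K_{X_0}$ and $\sigma_1 = 1$. Evaluation on $\wal_1$ identifies $\wV$ with the space of primitives of sections of $K_{X_0}$. These are the functions $G/F$ with $\deg G \leq g$. Hence $\Gamma = R_g$, and $\Osc^1 \Gamma$ is its tangent developable.
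\end{example}

The projection $\wV \rightarrow V$ with kernel $A$ takes cycles on $\Osc^s \Gamma$ to cycles on the image of $X_0$, since $e(x)$ is in $E_x$. We now show that every cycle is obtained in this way.

\begin{proposition} \label{prop:lift}
The induced map $K_{p,1}(\Osc^s \Gamma) \rightarrow K_{p,1}(V)$ is surjective.
\end{proposition}

\begin{proof}
Let $\omega \in V \otimes \bigwedge^p V$ be a cycle, so $\iota_e \omega(e) = 0$. For any nonzero $v \in V$, the $\bigwedge^k V$-valued rational function
\[
\xi_v = \frac{v \wedge \omega(e)}{e(v)}
\]
satisfies $\iota_e \xi_v = \omega(e)$. It is regular on $X_0$ at each point where the section $v$ does not vanish. Fix one of these functions and call it $\xi$.

Consider the map
\[
v \mapsto v - \sum_i \alpha_i(v) \, a_i
\]
from $V$ to $\wV$, which depends rationally on the point of $\PP^1$, and let $\Theta : \bigwedge V \rightarrow \bigwedge \wV$ be the induced homomorphism of exterior algebras. It is the identity modulo the ideal generated by $A$, and it satisfies
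\begin{equation} \label{eq:theta}
\iota_{\wal_i} \Theta = 0, \qquad \iota_e \Theta = \Theta \, \iota_e, \qquad d\Theta = - \sum_i \sigma_i \, a_i \wedge \Theta \, \iota_e .
\end{equation}
The map $\Theta$ is regular away from the cusps. At a cusp, with local coordinate $t$ and a local trivialization of $L$ on $X_0$, the polar part of each $\alpha_i$ is a multiple of $e(0)/t$. Thus the polar part of $\Theta$ on $V$ has rank at most one, and is equal to $t^{-1} a \otimes e(0)$ for some $a \in A$. Since $a \wedge a = 0$, it follows that on the whole exterior algebra
\begin{equation} \label{eq:pole}
\Theta = \Theta_0 + t^{-1} a \wedge \Theta_0 \, \iota_{e(0)},
\end{equation}
where $\Theta_0$ is regular at $t = 0$.

\medskip

\noindent \emph{Step 1: The differential $\Theta(d\xi)$ is exact.} Fix a point of $X_0$, and choose a section $v$ that does not vanish there. The difference $\zeta = \xi - \xi_v$ is killed by $\iota_e$. By \eqref{eq:theta}, we have $d(\Theta \zeta) = \Theta(d\zeta)$, and hence
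\[
\Theta(d\xi) = \Theta(d\xi_v) + d(\Theta \zeta).
\]
The first term on the right is regular at the corresponding point of $\PP^1$. This is clear at a smooth point, and at a cusp it follows from \eqref{eq:pole}, because $d\xi_v$ vanishes there. So $\Theta(d\xi)$ has no residues, and there is a $\bigwedge^k \wV$-valued rational function $\wxi$ such that
\[
d\wxi = \Theta(d\xi).
\]
We choose the constant of integration so that $\wxi$ is congruent to $\xi$ modulo the ideal generated by $A$.

\medskip

\noindent \emph{Step 2: The rational section $\iota_e \wxi$ of $L \otimes \bigwedge^p \wV$ is regular on $X_0$.} With the notation of Step 1, put $\eta = \wxi - \Theta\zeta$. Then $\iota_e \wxi = \iota_e \eta$, and $d\eta = \Theta(d\xi_v)$ is regular at the chosen point of $\PP^1$. Hence $\eta$ and $\iota_e \eta$ are regular there as well. If the point is a cusp, we must also check that
\[
(\iota_e \eta)' = \iota_{e'} \eta + \Theta \, \iota_e \xi_v'
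\]
vanishes at $t = 0$. The first term vanishes because $e'(0) = 0$. For the second, write $\xi_v' = t\,\theta$ with $\theta$ regular. By \eqref{eq:pole}, its value at $t = 0$ is
\[
a \wedge \Theta_0(0) \, \iota_{e(0)} \iota_{e(0)} \theta(0) = 0 .
\]

\medskip

\noindent \emph{Step 3: Construction of the lift.} Since $V$ is the complete space of sections of $L$, Step 2 gives an element $\omega_1 \in V \otimes \bigwedge^p \wV$ such that $\omega_1(e) = \iota_e \wxi$. By \eqref{eq:theta}, the differential $d\wxi$ is killed by each $\iota_{\wal_i}$, so
\[
d(\iota_{\wal_i} \wxi) = \sigma_i \, \iota_e \wxi = \sigma_i \, \omega_1(e) = d \big( \omega_1(\alpha_i) \big).
\]
Therefore $\kappa_i = \iota_{\wal_i} \wxi - \omega_1(\alpha_i)$ is a constant element of $\bigwedge^p \wV$. Define
\[
\wom = \omega_1 + \sum_i a_i \otimes \kappa_i \ \in \ \wV \otimes \bigwedge\nolimits^p \wV .
\]
The identity $\wom(u) = \iota_u \wxi(x)$ holds for $u = e(x)$ and for $u = \wal_i(x)$, and hence for all $u \in E_x$. It follows that $\iota_u \wom(u) = 0$ for all such $u$, so $\wom$ is a cycle on $\Osc^s \Gamma$. Modulo the ideal generated by $A$, we have $\wom(e) \equiv \iota_e \xi = \omega(e)$. Since the values of $e$ span $V^*$, the image of $\wom$ in $V \otimes \bigwedge^p V$ is $\omega$.
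\end{proof}

Combining this with the results of \S\ref{sec:osc}, we obtain a bound that holds on every cuspidal curve, regardless of the position of the cusps.

\begin{theorem} \label{thm:cusp}
Let $F$ be a torsion free sheaf of rank one on a cuspidal curve $X_0$ of arithmetic genus $g$, with $h^0(F) = r+1 \geq 2$ and $h^1(F) = s$. Then $(r+1)s \leq g$, and
\[
b_{p,1}(H^0(F)) \leq b_{p,1}(\Osc^s R_{r+s}) \quad \mbox{ for all } p \geq 1.
\]
\end{theorem}

\begin{proof}
The subsheaf of $F$ generated by its global sections has the same sections as $F$, and its first cohomology has dimension $s' \geq s$. At an ordinary cusp, a torsion free module of rank one is isomorphic either to the local ring or to its normalization. So this subsheaf is the pushforward of a globally generated line bundle $L$ on a partial normalization of $X_0$, which is a cuspidal curve with $g' \leq g$ cusps.

The first inequality is the Brill--Noether bound of \cite{EH83}. Indeed, each cusp is a ramification point of weight at least $r$ for the linear series $H^0(L)$ on $\PP^1$, and the total weight is $(r+1)(\deg L - r) = (r+1)(g' - s')$. Hence $(r+1)s' \leq g'$.

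For the second, choose $s$ independent sections of the Serre dual of $L$, and let $\Gamma \subset \PP^{r+s}$ be the curve given by Lemma~\ref{lem:curve}. By Propositions~\ref{prop:lift} and~\ref{prop:osc}(1),
\[
b_{p,1}(H^0(F)) \leq b_{p,1}(\Osc^s \Gamma) \leq b_{p,1}(\Osc^s R_{r+s}). \qedhere
\]
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:betti}} \label{sec:proof}

It remains to specialize from a general curve to a cuspidal curve. The number of sections may jump in the limit, so we first prove a statement that allows for this.

\begin{proposition} \label{prop:special}
Let $X$ be a general curve of genus $g$, let $L$ be a special line bundle on $X$, and let $p \geq 1$. Then there is an integer $j \geq 0$ such that $(r+1+j)(s+j) \leq g$ and
\[
b_{p,1}(X,L) \leq b_{p,1}(\Osc^{s+j} R_{r+s+2j}).
\]
\end{proposition}

\begin{proof}
There are only finitely many values of $d$, $r$, and $p \leq r+1$ to consider, so we may fix them. The pairs $(X,L)$ for which the conclusion fails form a constructible subset of the universal Picard variety. Suppose that its image in $\cM_g$ contains a dense open set.

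Let $X_0$ be a cuspidal curve with $g$ cusps. It is smoothable, and the smooth fibers of its versal deformation dominate $\cM_g$. We can therefore find a flat projective family $\cX$, over a discrete valuation ring $R$ with residue field $\CC$ and uniformizer $\pi$, whose special fiber is $X_0$ and whose generic fiber is smooth and carries a line bundle $L$ for which the conclusion fails. The relative compactified Jacobian is proper \cite{AK80}. So, after a finite extension of $R$, the bundle $L$ extends to an $R$-flat sheaf $\cL$ whose special fiber $F$ is torsion free of rank one.

The module $W = H^0(\cX, \cL)$ is free of rank $r+1$ over $R$, and $V_0 = W/\pi W$ is a subspace of $H^0(F)$. Since $\chi(F) = \chi(L)$, there is an integer $j \geq 0$ such that
\[
h^0(F) = r+1+j \quad \mbox{ and } \quad h^1(F) = s+j .
\]
Let $O$ be the local ring of $\cX$ at the generic point of $X_0$. A trivialization of $\cL$ at this point embeds $W$ in $O$, and multiplication gives the Koszul map
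\[
W \otimes_R \bigwedge\nolimits^p W \rightarrow O \otimes_R \bigwedge\nolimits^{p-1} W .
\]
The target is torsion free over $R$, so the kernel is a direct summand of the source. Its rank is the dimension of the space of cycles for $L$, and its reduction modulo $\pi$ consists of cycles for $V_0$. Together with \eqref{eq:sub}, this gives
\[
b_{p,1}(H^0(L)) \leq b_{p,1}(V_0) \leq b_{p,1}(H^0(F)).
\]
Theorem~\ref{thm:cusp}, applied to $F$, now shows that the conclusion holds for $L$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:betti}]
If $s = 0$, both theorems follow from Proposition~\ref{prop:osc}, applied to the image of $X$ in $\PP^r$. Assume that $s \geq 1$, and let $j$ be as in Proposition~\ref{prop:special}.

Suppose $p \geq r/(s+1)$. Since $p \geq 1$, we have $r + j \leq (s+j+1)p$, and hence
\[
r + s + 2j < (s+j+1)(p+1).
\]
By Proposition~\ref{prop:osc}(3), it follows that $K_{p,1}(X,L) = 0$. This proves Theorem~\ref{thm:main}.

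Next, suppose $p = 1$ and $r \geq s$. The difference $(r+s+2j) - 2(s+j) = r-s$ does not depend on $j$, so Proposition~\ref{prop:osc}(2) gives $b_{1,1}(X,L) \leq \binom{r-s}{2}$.

Finally, if $j \geq 1$, then $(r+2)(s+1) \leq g$, which means that $\rho \geq r+s+2$. So $j = 0$ whenever $\rho \leq r+s+1$, and this completes the proof of Theorem~\ref{thm:betti}.
\end{proof}

\begin{thebibliography}{AFPRW19}

\bibitem[AEFY21]{AEFY21}
T.~Abe, N.~Enomoto, M.~Feigin, and M.~Yoshinaga, \emph{Free reflection multiarrangements and quasi-invariants}, arXiv:2112.06738.

\bibitem[AF11]{AF11}
M.~Aprodu and G.~Farkas, \emph{Koszul cohomology and applications to moduli}, Clay Math. Proc. \textbf{14} (2011), 25--50.

\bibitem[AFPRW19]{AFPRW19}
M.~Aprodu, G.~Farkas, \c{S}.~Papadima, C.~Raicu, and J.~Weyman, \emph{Koszul modules and Green's conjecture}, Invent. Math. \textbf{218} (2019), 657--720.

\bibitem[AK80]{AK80}
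A.~Altman and S.~Kleiman, \emph{Compactifying the Picard scheme}, Adv. Math. \textbf{35} (1980), 50--112.

\bibitem[BC11]{BC11}
Yu.~Berest and O.~Chalykh, \emph{Quasi-invariants of complex reflection groups}, Compos. Math. \textbf{147} (2011), 965--1002.

\bibitem[BEG03]{BEG03}
Yu.~Berest, P.~Etingof, and V.~Ginzburg, \emph{Cherednik algebras and differential operators on quasi-invariants}, Duke Math. J. \textbf{118} (2003), 279--337.

\bibitem[EH83]{EH83}
D.~Eisenbud and J.~Harris, \emph{Divisors on general curves and cuspidal rational curves}, Invent. Math. \textbf{74} (1983), 371--418.

\bibitem[Eis92]{Eis92}
D.~Eisenbud, \emph{Green's conjecture: an orientation for algebraists}, in: Free resolutions in commutative algebra and algebraic geometry (Sundance, 1990), Jones and Bartlett, 1992, 51--78.

\bibitem[Far09]{Far09}
G.~Farkas, \emph{Koszul divisors on moduli spaces of curves}, Amer. J. Math. \textbf{131} (2009), 819--867.

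\bibitem[FJP20]{FJP20}
G.~Farkas, D.~Jensen, and S.~Payne, \emph{The Kodaira dimensions of $\overline{\mathcal{M}}_{22}$ and $\overline{\mathcal{M}}_{23}$}, arXiv:2005.00622.

\bibitem[FK16]{FK16}
G.~Farkas and M.~Kemeny, \emph{The generic Green--Lazarsfeld secant conjecture}, Invent. Math. \textbf{203} (2016), 265--301.

\bibitem[FO11]{FO11}
G.~Farkas and A.~Ortega, \emph{The maximal rank conjecture and rank two Brill--Noether theory}, Pure Appl. Math. Q. \textbf{7} (2011), 1265--1295.

\bibitem[FWY23]{FWY23}
M.~Feigin, Z.~Wang, and M.~Yoshinaga, \emph{Integral expressions for derivations of multiarrangements}, arXiv:2309.01287.

\bibitem[GGOR03]{GGOR03}
V.~Ginzburg, N.~Guay, E.~Opdam, and R.~Rouquier, \emph{On the category $\mathcal{O}$ for rational Cherednik algebras}, Invent. Math. \textbf{154} (2003), 617--651.

\bibitem[Gre84]{Gre84}
M.~Green, \emph{Koszul cohomology and the geometry of projective varieties}, J. Differential Geom. \textbf{19} (1984), 125--171.

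\bibitem[JP16]{JP16}
D.~Jensen and S.~Payne, \emph{Tropical independence II: The maximal rank conjecture for quadrics}, Algebra Number Theory \textbf{10} (2016), 1601--1640.

\bibitem[Lar17]{Lar17}
E.~Larson, \emph{The maximal rank conjecture}, arXiv:1711.04906.

\bibitem[Laz86]{Laz86}
R.~Lazarsfeld, \emph{Brill--Noether--Petri without degenerations}, J. Differential Geom. \textbf{23} (1986), 299--307.

\bibitem[Laz89]{Laz89}
R.~Lazarsfeld, \emph{A sampling of vector bundle techniques in the study of linear series}, in: Lectures on Riemann surfaces (Trieste, 1987), World Scientific, 1989, 500--559.

\bibitem[LLP26]{LLP26}
J.~Lee, L.~Li, and J.~Park, \emph{Graded Betti numbers of general curves of large degree}, arXiv:2609.11161.

\bibitem[LOTZ18]{LOTZ18}
F.~Liu, B.~Osserman, M.~Teixidor i Bigas, and N.~Zhang, \emph{The strong maximal rank conjecture and moduli spaces of curves}, arXiv:1808.01290.

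\bibitem[Rob26]{Rob26}
V.~Robu, \emph{The stratified and the strong maximal rank conjecture in $\mathbb{P}^3$ and $\mathbb{P}^4$}, arXiv:2605.24612.

\bibitem[Tei03]{Tei03}
M.~Teixidor i Bigas, \emph{Injectivity of the symmetric map for line bundles}, Manuscripta Math. \textbf{112} (2003), 511--517.

\bibitem[Ter02]{Ter02}
H.~Terao, \emph{Multiderivations of Coxeter arrangements}, Invent. Math. \textbf{148} (2002), 659--674.

\bibitem[Voi92]{Voi92}
C.~Voisin, \emph{Sur l'application de Wahl des courbes satisfaisant la condition de Brill--Noether--Petri}, Acta Math. \textbf{168} (1992), 249--272.

\bibitem[Voi02]{Voi02}
C.~Voisin, \emph{Green's generic syzygy conjecture for curves of even genus lying on a $K3$ surface}, J. Eur. Math. Soc. \textbf{4} (2002), 363--404.

\bibitem[Voi05]{Voi05}
C.~Voisin, \emph{Green's canonical syzygy conjecture for generic curves of odd genus}, Compos. Math. \textbf{141} (2005), 1163--1190.

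\bibitem[Zie89]{Zie89}
G.~Ziegler, \emph{Multiarrangements of hyperplanes and their freeness}, Contemp. Math. \textbf{90} (1989), 345--359.

\end{thebibliography}

\end{document}
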